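\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=26mm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Van}{\mathrm V}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\setlist{itemsep=0.2em,topsep=0.4em}

\title{Claw-free graphs are asymptotically chromatic-choosable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every claw-free graph $G$ satisfies
$\ch(G)\le\chi(G)+C\chi(G)^{1-\delta}$, where $C$ and $\delta>0$ are absolute
constants. This establishes the Gravier--Maffray conjecture up to a
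lower-order term and, at that cost, removes the hypothesis of perfectness from
the recent theorem of Mishra, Narayanan and Shankar. We also prove the
conjecture exactly for all fuzzy circular interval graphs. The proof has three
steps: a polynomial argument for fuzzy circular interval graphs, a Ramsey-type
argument for graphs of bounded stability number, and a local random rounding
that shares each colour among the strips of the Chudnovsky--Seymour
decomposition. As a consequence, Kahn's asymptotic theorem on the list
chromatic index of multigraphs holds with a power-saving error term.
\end{abstract}

\noindent\textbf{Keywords:} List colouring, claw-free graphs, List Colouring Conjecture.\\
\textbf{Mathematics Subject Classification:} 05C15, 05C31, 05D40.

\section{Introduction}

A graph is \emph{$k$-choosable} if, whenever each vertex $v$ is given a list
$L(v)$ of at least $k$ colours, some proper colouring takes the colour of
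every vertex from its list. The least such $k$ is the \emph{choice number}
$\ch(G)$. It is never smaller than $\chi(G)$, and graphs for which the two
agree are called \emph{chromatic-choosable}. According to the List Colouring
Conjecture, line graphs of multigraphs have this property. Gravier and Maffray
proposed that the reason is the absence of a \emph{claw}, that is, of an
induced $K_{1,3}$.

\begin{conjecture}[Gravier--Maffray \cite{GM}]\label{conj}
Every claw-free graph $G$ satisfies $\ch(G)=\chi(G)$.
\end{conjecture}

Much of the exact progress concerns perfect graphs. Galvin \cite{Galvin}
treated line graphs of bipartite multigraphs, Gravier, Maffray and Pastor
\cite{GMP} claw-free perfect graphs with $\omega\le4$, and Narayanan, Vasudevan
and Somasundaram \cite{NVS} elementary graphs. Mishra, Narayanan and Shankar
\cite{MNS} then proved the conjecture for all claw-free perfect graphs.

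Less is known without perfectness. Greedy colouring gives $\ch\le2\chi-1$.
Chudnovsky and Seymour \cite{CS6} proved $\ch\le2\omega$ for connected
claw-free graphs with a stable set of size three, apart from one exceptional
family. Kahn \cite{Kahn96,Kahn00} proved $\ch=(1+o(1))\chi$ for line graphs,
first of simple graphs and then of multigraphs. To our knowledge, no such
estimate was known for claw-free graphs, or even for quasi-line graphs. We
prove it with a power saving.

\begin{theorem}\label{thm:main}
There are absolute constants $C$ and $\delta>0$ such that every claw-free
graph $G$ satisfies
\[
  \ch(G)\le\chi(G)+C\chi(G)^{1-\delta}.
\]
\end{theorem}

The error term appears to be new already for line graphs of multigraphs with
unrestricted multiplicities. Theorem~\ref{thm:main} does not settle
Conjecture~\ref{conj}. The exact statement contains the List Colouring
Conjecture and remains open, and for perfect graphs the theorem of \cite{MNS}
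is sharper.

We do obtain equality for one of the basic classes in the structure theory of
claw-free graphs, defined in Section~\ref{sec:strips}.

\begin{theorem}\label{thm:circular}
Every fuzzy circular interval graph is chromatic-choosable.
\end{theorem}

This class contains the cobipartite graphs, the peculiar graphs and the graphs
of interval type, which are treated separately in \cite{MNS}. It also contains
many imperfect graphs, among them the powers of cycles, for which the result
is due to Prowse and Woodall \cite{PW}. The case without fuzziness is covered
by the recent theorem of Tao \cite{Tao} that circular-arc graphs are
chromatic-choosable.

The proofs of Theorems~\ref{thm:main} and~\ref{thm:circular} do not rely on
the theorems of \cite{MNS}. In Corollary~\ref{cor:atom} we combine them with
those theorems to extend the exact equality $\ch=\chi$ to a class that
properly contains the claw-free perfect graphs.

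\subsection{Proof strategy}

A claw-free graph consists of \emph{strips} glued along cliques called
\emph{hubs}. Each strip is a fuzzy circular interval graph or has bounded
stability number. Section~\ref{sec:circular} handles the first kind by finding
a polynomial with a coefficient that counts ordinary colourings.
Section~\ref{sec:bounded} reduces the second kind to powers of cycles, by
dividing the classes of an optimal colouring into large, highly structured
groups.

The main difficulty is that a colour may be used only once on each hub,
while the lists inside different strips are unrelated. We let every colour
decide at random which strip may use it at each hub, imitating a random class
of a fixed optimal colouring. The decision must be local, since the order of
the graph is not bounded in terms of $\chi$. In Section~\ref{sec:packings} we
achieve this by merging the colour classes in pairs along short alternating
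paths. Rounding by such merges goes back to Arora, Frieze and Kaplan
\cite{AFK}; see also Chekuri, Vondr\'ak and Zenklusen \cite{CVZ}.

Large parts of strips then receive a fair share of every list. The remaining
hub vertices form the edge set of a multigraph of small multiplicity, which we
colour with a theorem of Delcourt and Postle \cite{DP}.

\section{Preliminaries}

\subsection{Notation and conventions}

Graphs are finite and simple, and multigraphs are loopless. We write
$\alpha(G)$ for the stability number and $[k]=\{1,\dots,k\}$. Logarithms are
natural. A parameter is \emph{large} if it exceeds a threshold that depends
only on constants already fixed. In a claw-free graph, a vertex has at most
two neighbours in any stable set. Hence $\Delta\le2\chi-2$ and
$\ch\le2\chi-1$ for nonempty claw-free graphs.

\subsection{Strips and hubs}\label{sec:strips}

\begin{definition}
A graph $G$ is a \emph{fuzzy circular interval graph} if there are a map
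$\varphi$ from $V(G)$ to a circle and finitely many closed arcs, each with two
distinct ends, such that the arcs cover the image of $\varphi$, no two arcs
share an end, and:
\begin{enumerate}[label=(F\arabic*)]
\item any two adjacent vertices are mapped into a common arc;
\item any two vertices mapped into a common arc are adjacent, except possibly
when they are mapped to its two different ends.
\end{enumerate}
\end{definition}

These are the thickenings of circular interval trigraphs of Chudnovsky and
Seymour. The class is closed under taking induced subgraphs. We use the global
structure theorem \cite[7.2]{CS5} in the following form. Its reduction to just
two kinds of pieces is made explicit by Hermelin, Mnich and van Leeuwen
\cite[Section~4]{HML}.

\begin{theorem}[Structure theorem \cite{CS5,HML}]\label{thm:structure}
There is an absolute constant $s\ge4$ with the following property. Every
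claw-free graph $G$ has a partition $\mathcal F$ of its vertex set into
\emph{strips}, and a family $(K_p)_{p\in P}$ of cliques called \emph{hubs},
such that:
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item every edge lies inside a strip or inside a hub;
\item every strip meets at most two hubs;
\item the intersection of any two hubs lies inside one strip;
\item every strip induces a fuzzy circular interval graph or a graph with
$\alpha\le s$.
\end{enumerate}
\end{theorem}

In the language of those papers, a component of $G$ either is itself as in
(S4), and is then a single strip, or has a strip-structure made of spots and
of stripes as in (S4). The hubs are the cliques at the vertices of the
strip-structure. Only the vertex of a spot lies in two hubs. We obtain (S3) by
uniting all spots with the same two hubs into one strip, which is a clique.

Call a claw-free graph \emph{basic} if it is as in (S4). Induced subgraphs of
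basic graphs are basic. An \emph{$N$-layering} of a graph is a partition of its
vertex set into \emph{layers}, indexed by the integers and each of size at most
$N$, such that every edge lies within one layer or joins consecutive layers.

\begin{lemma}\label{lem:layering}
Every $k$-colourable basic graph has an $sk$-layering.
\end{lemma}

\begin{proof}
If $\alpha\le s$, one layer suffices. Otherwise number the vertices
$0,\dots,n-1$ in their order around the circle. The vertices in an arc are
covered by two cliques, so adjacent vertices have cyclic distance less than
$2k$. Put vertex $i$ in layer $\lfloor\min\{i,n-i\}/(2k)\rfloor$. Each layer
has at most $4k$ vertices.
\end{proof}

\subsection{Algebraic and probabilistic tools}

We use the coefficient form of Alon's Combinatorial Nullstellensatz
\cite{Alon}; a proof is given in \cite[Section~2.5]{MNS}. Let
$Q\in\mathbb R[x_1,\dots,x_n]$ have degree at most $(k-1)n$. Let
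$T_1,\dots,T_n$ be $k$-element sets of reals, and put
$\psi_i(x)=\prod_{a\in T_i}(x-a)$. Then
\begin{equation}\label{eq:coefficient}
 [x_1^{k-1}\cdots x_n^{k-1}]\,Q
 =\sum_{a\in T_1\times\dots\times T_n}\frac{Q(a)}{\prod_i\psi_i'(a_i)}.
\end{equation}

Chernoff's inequality says that if $X$ is a sum of independent indicator
variables and $\EE X\ge\mu$, then
$\PP(X<(1-\varepsilon)\mu)\le e^{-\varepsilon^2\mu/2}$. The Local Lemma says
that finitely many events can all be avoided if each has probability at most
$q$, each is mutually independent of all but $d$ of the others, and
$eq(d+1)\le1$.

\begin{theorem}[Delcourt--Postle \cite{DP}]\label{thm:DP}
There is $\beta>0$ such that the following holds for large $D$. Let $M$ be a
multigraph with multiplicities at most $D^{2/3}$. Suppose that every edge has
a list of at least $(1+D^{-\beta})D$ colours, and that at every vertex each
colour occurs in the lists of at most $D$ incident edges. Then $M$ has a proper
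edge colouring from these lists.
\end{theorem}

This is \cite[Theorem~1.16]{DP} with no forbidden configurations, applied to
the hypergraph of triples $\{e,(z,c),(z',c)\}$, where $e=zz'$ and $c$ is in the
list of $e$. Results of this kind originate with Kahn \cite{Kahn96} and Molloy
and Reed \cite{MR}.

\subsection{Separating lists along a layering}

Dividing the colours at random among the parts of a graph is a standard device
\cite{Alon92}. The next lemma is a version for layered graphs of arbitrary
order, in which the division may be prescribed on a set $B$.

\begin{lemma}[Separation]\label{lem:separation}
Let $0<\eta<1$, and let $H$ be a graph with an $N$-layering and a vertex
partition $W_1,\dots,W_t$. Let $n_1,\dots,n_t$ be reals with
$\eta^2n_j\ge60\log(10N/\eta)$, and let $L$ be a list assignment with
$|L(v)|\ge\sum_jn_j$ for all $v$.

Let $B\subseteq V(H)$, and let $T$ be the set of vertices whose layer is within
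$8/\eta$ of the layer of a vertex of $B$. Suppose that $\lambda$ labels the
colours with elements of $[t]$ so that every $v\in T\cap W_j$ has at least
$n_j$ colours of label $j$ in its list. Then there are sublists
$L'(v)\subseteq L(v)$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|L'(v)|\ge(1-\eta)n_j$ for $v\in W_j$;
\item adjacent vertices in different parts have disjoint sublists;
\item for $v\in B\cap W_j$, every colour of $L'(v)$ has label $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $g=\lceil3/\eta\rceil\le4/\eta$, and let the \emph{block} $D_r$ consist of
layers $rg+1,\dots,rg+g$. For each $r$ we choose a labelling $\lambda_r$ such
that every $v\in W_j\cap(D_r\cup D_{r+1})$ has at least $(1-\eta/3)n_j$ colours
of label $j$. If $D_r\cup D_{r+1}$ meets $B$, then it lies in $T$, and we take
$\lambda_r=\lambda$. Otherwise label the colours independently, using $j$ with
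probability $n_j/\sum_in_i$. Each of the at most $8N/\eta$ relevant vertices
fails with probability at most $e^{-\eta^2n_j/18}<\eta/(10N)$, so a suitable
$\lambda_r$ exists.

Now fix $r$, and give each colour $c$ an independent, uniformly random
\emph{barrier} among the $g$ layers of $D_r$. A vertex $v\in D_r\cap W_j$ keeps
$c\in L(v)$ if either $v$ lies before the barrier and $\lambda_{r-1}(c)=j$, or
$v$ lies after the barrier and $\lambda_r(c)=j$. The expected number of colours
kept is at least $(1-\eta/3)^2n_j\ge n_j/3$. Since $(1-\eta/3)^3\ge1-\eta$, the
probability that $v$ violates (a) is at most $e^{-\eta^2n_j/54}<\eta/(10N)$.
We can therefore fix barriers for which (a) holds throughout $D_r$.

Two adjacent vertices that both keep $c$ consult the same labelling. Indeed,
either they lie in one block on the same side of the barrier, or they lie in
the last layer of some $D_r$ and the first layer of $D_{r+1}$. This gives (b).
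If $D_r$ meets $B$, then $\lambda_{r-1}=\lambda_r=\lambda$, which gives (c).
\end{proof}

\section{Fuzzy circular interval graphs}\label{sec:circular}

We construct a multiple of the graph polynomial for which every proper
colouring contributes exactly $1$ to \eqref{eq:coefficient}. The search for
such a polynomial was prompted by Tao's theorem \cite{Tao}, which also rests on
the Nullstellensatz. The idea of moving a Vandermonde factor across an
incomplete pair comes from \cite[Section~6]{MNS}. For an ordered set of
vertices $A=(a_1,\dots,a_j)$, write $\Van(A)=\prod_{i<l}(x_{a_l}-x_{a_i})$.

\begin{proof}[Proof of Theorem~\ref{thm:circular}]
Fix a representation of $G$ and a proper colouring $f$ with $k=\chi(G)$
colours. Join any two vertices that are mapped into a common arc and have
different colours. The representation and $f$ remain valid, and it suffices to
treat the new graph. The nonadjacent pairs in an arc now form a matching
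between its two ends, and the two vertices of each pair have the same colour.

\emph{Cliques.}
Orient the circle. For each point $p$ in the image of $\varphi$, choose an arc
$I_p$ containing $p$ whose part from its first end to $p$ is as long as
possible. Let $U_p$ be the set of vertices mapped into this part. By (F1),
every edge can be written as $uv$ with $u\in U_{\varphi(v)}$.

Let $a_1b_1,\dots,a_jb_j$ be the nonadjacent pairs in $U_p$. If $j>0$, then
$p$ is the last end of $I_p$, and we name the vertices so that the $b_i$ are
mapped to $p$ and the $a_i$ to the first end $p'$ of $I_p$. Put
$A_p=(a_1,\dots,a_j)$ and $B_p=(b_1,\dots,b_j)$. Since no two arcs share an
end, the sets $A_p$ are pairwise disjoint, and $B_{p'}$ is empty whenever $A_p$
is nonempty.

The clique $U_p\setminus B_p$ carries all the colours that occur on $U_p$.
Enlarge it to a clique $C_p$ of size $k$ by adding new vertices, adjacent to
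one another and to all of $U_p$. Doing this for every $p$ gives a graph $G^+$,
on $n$ vertices say, to which $f$ extends as a proper $k$-colouring.

For a vertex $v$ that is mapped to $p$ or was added for $p$, put
\[
 R(v)=\begin{cases}
 C_p\setminus\{v\},&v\notin B_p,\\
 C_p\setminus\{a_i\},&v=b_i\in B_p.
 \end{cases}
\]
In both cases $R(v)\cup\{v\}$ is a clique of size $k$. Every edge $uv$ of $G^+$
satisfies $u\in R(v)$ or $v\in R(u)$, unless it lies inside some $B_p$. An edge
inside some $A_p$ satisfies both conditions, because $B_{p'}$ is empty.

\emph{The polynomial.}
It follows that
\[
 Q=\prod_{v\in V(G^+)}\ \prod_{u\in R(v)}(x_v-x_u)\cdot
   \prod_p\frac{\Van(B_p)}{\Van(A_p)}
\]
is, up to sign, a product of $(k-1)n$ factors $x_u-x_v$ with $uv\in E(G^+)$, in
which every edge occurs at least once. Thus $Q$ is nonzero exactly at the
proper colourings of $G^+$.

Apply \eqref{eq:coefficient} with every $T_v=[k]$, and put
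$\psi(x)=\prod_{i\in[k]}(x-i)$. In a proper colouring of $G^+$ from $[k]$,
every clique of size $k$ uses all the colours. Hence
$\prod_{u\in R(v)}(x_v-x_u)=\psi'(x_v)$ for every $v$. Moreover, each $b_i$ has
the colour of $a_i$, so $\Van(B_p)=\Van(A_p)\ne0$. Every proper colouring
therefore contributes $1$, and the coefficient of $\prod_vx_v^{k-1}$ in $Q$ is
the number of proper $k$-colourings of $G^+$. This number is positive.

Now identify the colours of arbitrary lists of size $k$ with real numbers, and
apply \eqref{eq:coefficient} to these lists. Some term is nonzero, so $G^+$,
and with it $G$, is $k$-choosable.
\end{proof}

Let $C_{rm}^{m-1}$ be the graph on $\mathbb Z_{rm}$ in which distinct vertices
are adjacent if their cyclic distance is less than $m$. It is a circular
interval graph, and reduction modulo $m$ colours it properly. It is therefore
$m$-choosable, as was first shown in \cite{PW}.

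\section{Graphs of bounded stability number}\label{sec:bounded}

\subsection{A structured family of colour classes}

\begin{lemma}\label{lem:subfamily}
There is $\kappa\in(0,1]$ such that the following holds for every large finite
set $I$. Let $H$ be claw-free with $\alpha(H)\le s$, and let $(V_i)_{i\in I}$
be disjoint nonempty stable sets of $H$. Then there is $J\subseteq I$ with
$|J|\ge|I|^\kappa$ such that $H[\bigcup_{i\in J}V_i]$ is $|J|$-choosable.
\end{lemma}

\begin{proof}
To \emph{shrink} $I$ is to replace it by a subset whose size is at least a
fixed positive power of $|I|$, and to discard all vertices outside the
corresponding stable sets. We shrink a bounded number of times. Order $I$
linearly.

\emph{Columns.}
Shrink so that all $V_i$ have the same size $t\le s$, and write
$V_i=\{(i,1),\dots,(i,t)\}$. Call $A_a=\{(i,a):i\in I\}$ a \emph{column}. By the
Erd\H os--Szekeres bound on Ramsey numbers, an $n$-vertex graph with
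$\alpha\le s$ has a clique of size at least $n^{1/s}-1$. Shrinking $t$ times,
we make every column a clique. Claw-freeness then gives
\begin{equation}\label{eq:one}
 \text{a vertex of $A_a$ has at most one neighbour in each set $V_j\setminus A_a$.}
\end{equation}

\emph{Removing rainbow triangles.}
A triangle is \emph{rainbow} if it meets three columns. Suppose that adjacent
vertices $x=(i,a)$ and $y=(j,b)$, with $a\ne b$, have at least $|I|^{1/2}$
common neighbours in a third column $A_d$. Let $J$ be the set of indices of
these neighbours, so that $i,j\notin J$, and put $u=(i,d)$. Then $u$ is not
adjacent to $x$, and by \eqref{eq:one} it is not adjacent to $y$. Also by
\eqref{eq:one}, for $h\in J$ the neighbours of $x$ in $V_h$ are $(h,a)$ and
$(h,d)$, and those of $y$ are $(h,b)$ and $(h,d)$.

Let $w\in V_h\setminus A_d$ be adjacent to $(l,d)$, where $h,l\in J$. One of
$x,y$ is not adjacent to $w$. That vertex, $u$ and $w$ are three neighbours of
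$(l,d)$, so $u$ is adjacent to $w$. By \eqref{eq:one}, each $V_h$ contains at
most one such $w$. Shrink to a subset of $J$ for which these vertices $w$ all
lie in one column. Now $A_d$ has neighbours in at most one other column, and
never again meets a rainbow triangle. This step can therefore occur at most $t$
times.

When it no longer applies, there are at most $t^3|I|^{5/2}$ rainbow triangles,
each using three distinct indices. Keep each index independently with
probability $q=|I|^{-3/4}/(2t^{3/2})$, and delete one index from each surviving
rainbow triangle. On average at least $\frac34q|I|$ indices remain. Thus we can
shrink so that no rainbow triangle is left.

Neighbours of a vertex in two different other columns are now nonadjacent.
Hence each vertex has neighbours in at most two other columns. Shrink so that
these two columns can be chosen to depend only on the column of the vertex.
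Call two columns \emph{linked} if there is an edge between them. Each column is
linked to at most two others.

\emph{Ordering.}
Let $A$ be a column linked to two columns $A^-$ and $A^+$, and write
$N^\pm(x)=N(x)\cap A^\pm$. For distinct $x,x'\in A$ we have
\begin{equation}\label{eq:nested}
 N^+(x)\subseteq N^+(x')\quad\text{or}\quad N^-(x)\subseteq N^-(x').
\end{equation}
Otherwise $x$ is the centre of a claw whose leaves are $x'$, a vertex of
$N^+(x)\setminus N^+(x')$ and a vertex of $N^-(x)\setminus N^-(x')$.

From now on keep the sets $N^\pm(x)$ fixed, even when vertices are discarded,
and put $e(x)=|N^-(x)|-|N^+(x)|$. For every such column $A$, shrink so that:
\begin{itemize}
\item the sets $N^+(x)$, $x\in A$, are all equal or pairwise distinct, and
likewise the sets $N^-(x)$;
\item $e(x)$ is a weakly monotone function of the index of $x$.
\end{itemize}
The second requirement uses the monotone subsequence theorem. If the sets
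$N^+(x)$ are all equal, then $A$ is no longer linked to $A^+$, since no vertex
has a neighbour with its own index. The same holds for $A^-$.

Suppose that $A$ is still linked to both columns, so that both families consist
of distinct sets. Let $x,x'\in A$ have indices $i,j$. If $x$ is adjacent to the
vertex of $A^+$ with index $j$, then $N^+(x)\not\subseteq N^+(x')$. By
\eqref{eq:nested}, $N^-(x)\subsetneq N^-(x')$. Applying \eqref{eq:nested} with
$x$ and $x'$ exchanged gives $N^+(x')\subseteq N^+(x)$, so $e(x)<e(x')$.
Symmetrically, $e(x)<e(x')$ if $x'$ is adjacent to the vertex of $A^-$ with
index $i$. Thus the edges from $A^-$ to $A$ and from $A$ to $A^+$ either all
increase the index or all decrease it.

\emph{Powers of cycles.}
Rename the remaining indices $1,\dots,m$, in order. Under linking, the columns
form disjoint paths and cycles. Take one of these, with $r$ columns, and number
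its columns $1,\dots,r$ along it. If $r\ge3$, the previous paragraph lets us
choose the direction so that $(i,h)$ is adjacent to $(j,h+1)$ only when $i<j$,
with $h$ read modulo $r$. Then $(i,h)\mapsto hm-i$ embeds the graph on these
columns as a subgraph of $C_{rm}^{m-1}$. The same map works for $r\le2$, since
the only nonadjacent pairs of $C_{2m}^{m-1}$ are the antipodal ones. Hence the
remaining graph is $m$-choosable.
\end{proof}

\subsection{Choosability of basic graphs}

\begin{theorem}\label{thm:basic}
There is $\gamma>0$ such that, for every large real $m$, every basic graph $H$
with $\chi(H)\le m$ satisfies $\ch(H)\le m+m^{1-\gamma}$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:circular} we may assume that $\alpha(H)\le s$. Take an
optimal colouring. While at least $\sqrt m$ classes remain, use
Lemma~\ref{lem:subfamily} to remove a group of them. This gives sets $W_j$,
$j\ge1$, where $W_j$ is a union of $m_j\ge m^{\kappa/2}$ classes and $H[W_j]$
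is $m_j$-choosable. The set $W_0$ of remaining vertices has size at most
$m_0=s\sqrt m$.

Apply Lemma~\ref{lem:separation} with a single layer, $N=sm$, $B=\varnothing$,
$\eta=m^{-\kappa/6}$ and $n_j=m_j/(1-\eta)$. This is allowed because
$\eta^2n_j\ge m^{\kappa/6}$. Each part can be coloured from its sublists, and
these colourings are compatible. Therefore
$\ch(H)\le\lceil(m+s\sqrt m)/(1-\eta)\rceil$, and $\gamma=\kappa/7$ suffices.
\end{proof}

\section{Random packings}\label{sec:packings}

Fix strips and hubs as in Theorem~\ref{thm:structure}. We identify a hub $K_p$
with its index $p$, and call the elements of $P\dot\cup\mathcal F$
\emph{nodes}. Let $\Gamma$ be the graph on $\mathcal F$ in which two strips are
adjacent if they meet a common hub. Distances between strips are measured in
$\Gamma$. Throughout this section $k$ is large, and
\[
 \rho=k^{-1/10},\qquad \ell=\lceil k^{1/8}\rceil .
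\]

\begin{definition}
A \emph{packing} $\sigma$ assigns to every strip $F$ a set $\sigma(F)$ of hubs
that meet $F$, so that these sets are pairwise disjoint. If
$\sigma(F)\ne\varnothing$, then $F$ \emph{occupies} the nodes in
$\sigma(F)\cup\{F\}$. A node is \emph{free} if no strip occupies it.

A \emph{weighting} is a function $a$ from the nodes to $[0,2k^{-1/2}]$ with sum
at most $1$. We write $a(\sigma)$ for the total weight of the occupied nodes.
\end{definition}

\subsection{Merging two packings}

Let $\sigma,\sigma'$ be packings and let $\pi\in[0,1]$. Distinct strips $F,F'$
\emph{conflict} if $\sigma(F)$ meets $\sigma'(F')$ or $\sigma'(F)$ meets
$\sigma(F')$. A strip conflicts with at most one other strip through each of
its hubs. The conflict graph is therefore a subgraph of $\Gamma$ with maximum
degree at most two. The \emph{$\pi$-merge} $\sigma^*$ of $\sigma$ and $\sigma'$
is obtained as follows.
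\begin{enumerate}
\item Delete each strip from the conflict graph independently with
probability $\rho$.
\item Delete every remaining component with more than $\ell$ strips.
\item Independently for each surviving component, let $\sigma^*$ agree on it
with $\sigma$ with probability $\pi$, and with $\sigma'$ otherwise. Put
$\sigma^*(F)=\varnothing$ for every deleted strip $F$.
\end{enumerate}
For the last step we give every strip its own coin, and each component uses
the coin of its first strip in a fixed order. Conflicting survivors make the
same choice, so $\sigma^*$ is a packing. The value $\sigma^*(F)$ is determined
by the values of $\sigma,\sigma'$ and the random choices at strips within
distance $\ell$ of $F$.

\begin{lemma}[Merging]\label{lem:merge}
The $\pi$-merge has the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $F$ be a strip, let $\tau\ne\varnothing$, and put
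$x=\pi\mathbf 1[\sigma(F)=\tau]+(1-\pi)\mathbf 1[\sigma'(F)=\tau]$. Then
$(1-2\rho)x\le\PP(\sigma^*(F)=\tau)\le x$.
\item For every weighting $a$,
$\EE\,|a(\sigma^*)-\pi a(\sigma)-(1-\pi)a(\sigma')|\le3\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $F$ is deleted in the second step, then some path of $\lfloor\ell/2\rfloor$
strips starting at $F$ survived the first step. There are at most two such
paths in the conflict graph. Thus $F$ is deleted with probability at most
$\rho+2(1-\rho)^{\lfloor\ell/2\rfloor}\le2\rho$. This proves (a).

For (b), let $y_F$ and $y'_F$ be the weights of the nodes that $F$ occupies in
$\sigma$ and $\sigma'$. Each is at most $6k^{-1/2}$, and each has sum at most
$1$ over all strips. Condition on the deletions. The mean of $a(\sigma^*)$ is
then the sum of $\pi y_F+(1-\pi)y'_F$ over the surviving strips. On average
this differs from $\pi a(\sigma)+(1-\pi)a(\sigma')$ by at most $2\rho$. The
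conditional variance is at most
\[
 \sum_{X}\max\Bigl\{\sum_{F\in X}y_F,\ \sum_{F\in X}y'_F\Bigr\}^2
 \le 6\ell k^{-1/2}\cdot2\le\rho^2,
\]
where $X$ ranges over the surviving components. Adding the two errors gives
(b).
\end{proof}

\subsection{The rounding lemma}

\begin{lemma}[Local rounding]\label{lem:rounding}
Let $k^{-1/100}\le\eta\le1/100$, and let $\sigma_1,\dots,\sigma_k$ be packings.
There is a random packing $\sigma$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\tau\ne\varnothing$ and $\sigma_i(F)=\tau$ for exactly $xk$ indices
$i$, then
\[
 (1-2\eta)x\le\PP(\sigma(F)=\tau)\le(1-\eta)x.
\]
\item If a node is free in at least $yk$ of the packings $\sigma_i$, then it is
free in $\sigma$ with probability at least $\max\{\eta,y\}$.
\item Any two nodes are both free with probability at least $\eta^2$.
\item For every weighting $a$ there is a constant $y$ with
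$\EE\,|a(\sigma)-y|\le k^{-1/12}$.
\item The packing $\sigma$ is a function of independent random variables
indexed by the strips, and $\sigma(F)$ depends only on those within distance
$k^{1/7}$ of $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Place $\sigma_1,\dots,\sigma_k$ at the leaves of a binary tree of depth
$\lceil\log_2k\rceil$. At each internal vertex, take the $\pi$-merge of the
packings at its two children, where $\pi$ is the proportion of its leaves that
lie below the first child. Finally, let $\sigma$ be the $(1-\eta)$-merge of the
packing at the root with the empty packing. All merges use independent
randomness. Each leaf passes through at most $h=\lceil\log_2k\rceil+1$ merges.

Induction with Lemma~\ref{lem:merge}(a) places $\PP(\sigma(F)=\tau)$ between
$(1-2\rho)^h(1-\eta)x$ and $(1-\eta)x$. Since $2\rho h\le\eta$, this proves
(a). Summing the upper bound over all ways of occupying the node in (b), we see
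that it is occupied with probability at most $(1-\eta)(1-y)$. This proves (b).

The last merge has no conflicts, so each strip independently receives
$\varnothing$ with probability at least $\eta$. Two given nodes are occupied by
at most two strips before that merge, which gives (c). By
Lemma~\ref{lem:merge}(b) and the triangle inequality, (d) holds for
$y=(1-\eta)\sum_ia(\sigma_i)/k$, with error at most $3\rho h\le k^{-1/12}$.
Finally, $\sigma(F)$ depends only on choices within distance
$h\ell\le k^{1/7}$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\beta$ and $\gamma$ from Theorems~\ref{thm:DP} and~\ref{thm:basic}, and
put
\[
 \delta=\min\{1/100,\ \beta/2,\ \gamma/2\},\qquad k=\chi(G),\qquad
 \eta=k^{-\delta}.
\]
The bound $\ch(G)\le2k-1$ covers bounded $k$ by the choice of $C$, so assume
that $k$ is large. We show that $G$ can be coloured from any lists $L$ of size
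at least $(1+10\eta)k$. Fix a proper colouring with classes $V_1,\dots,V_k$,
and fix strips and hubs as in Theorem~\ref{thm:structure}. Every hub has at
most $k$ vertices, so $\Gamma$ has maximum degree at most $2k$.

\medskip
\emph{Step 1: heavy types and light vertices.}
The \emph{type} of $i\in[k]$ in a strip $F$ is the set of hubs that meet
$V_i\cap F$. A nonempty type is \emph{heavy} in $F$ if at least $\sqrt k$
indices have it. Let $\sigma_i(F)$ be the type of $i$ if that type is heavy,
and $\varnothing$ otherwise. Since $V_i$ has at most one vertex in each hub,
$\sigma_i$ is a packing.

A vertex of $V_i\cap F$ is \emph{light} if it lies in a hub and
$\sigma_i(F)=\varnothing$. At most two types in $F$ contain a given hub. Hence
$F$ has at most $2\sqrt k$ light vertices in each hub, and at most $4\sqrt k$
in all.

For $\tau$ heavy in $F$ or empty, let $k_{F,\tau}$ be the number of indices $i$
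with $\sigma_i(F)=\tau$. Let $W_{F,\tau}$ be the set of non-light vertices of
$F$ in the corresponding classes. These sets partition the non-light vertices
of $F$, and
\begin{equation}\label{eq:type}
 \text{if $W_{F,\tau}$ meets the hub $p$, then $p\in\tau$.}
\end{equation}
Put $m_{F,\tau}=k_{F,\tau}$ for heavy $\tau$, and
$m_{F,\varnothing}=\max\{k_{F,\varnothing},\eta k\}$. Then
\begin{equation}\label{eq:m}
 \chi(G[W_{F,\tau}])\le m_{F,\tau},\qquad m_{F,\tau}\ge\sqrt k,\qquad
 \sum_\tau m_{F,\tau}\le(1+\eta)k .
\end{equation}

Use Lemma~\ref{lem:layering} to fix an $sk$-layering of the non-light vertices
of $F$. Let $B_F$ consist of those that lie in a hub, and let $T_F$ consist of
those whose layer is within $8/\eta$ of the layer of a vertex of $B_F$. The set
$B_F$ is covered by two cliques, so it meets at most four layers. Thus
$|T_F|\le k^2/2$.

We regard the light vertices as the edges of a multigraph $M$ on the nodes. A
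light vertex in two hubs joins those hubs. A light vertex in just one hub joins
that hub to its own strip. By (S3) and the count above, $M$ has multiplicities
at most $2\sqrt k$. Its degrees satisfy $d(p)\le k$ for hubs and
$d(F)\le4\sqrt k$ for strips.

\medskip
\emph{Step 2: the experiment for one colour.}
Let $\sigma$ be the random packing given by Lemma~\ref{lem:rounding}. Parts (a)
and (b) of that lemma show, for $\tau$ heavy in $F$ or empty, that
\begin{equation}\label{eq:share}
 \PP(\sigma(F)=\tau)\ge(1-2\eta)\,m_{F,\tau}/k .
\end{equation}
If a hub contains a light vertex of $V_i$, then it is free in $\sigma_i$. Since
also $d(F)\le\eta k$ for every strip, part (b) gives
\begin{equation}\label{eq:free}
 \PP(z\text{ is free})\ge\max\{\eta,\ d(z)/k\}\qquad\text{for every node }z.
\end{equation}

For an edge $e$ of $M$, let $q_e\ge\eta^2$ be the probability that both of its
ends are free. \emph{Mark} $e$ with probability $\eta^2/q_e$, independently of
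everything else. Let $X_z$ be the number of marked edges at $z$ whose other end
is free, and put $D=\lceil(1+\eta)\eta^2k\rceil$. We claim that
\begin{equation}\label{eq:load}
 \PP(X_z>D)\le\eta^3/2 .
\end{equation}

Given $\sigma$, the mean of $X_z/k$ is the total weight of the free nodes under
the weighting
\[
 a(z')=\sum_{e\text{ joins }z,z'}\frac{\eta^2}{q_ek},
\]
and its variance is at most $1/k$. By Lemma~\ref{lem:rounding}(d), there is a
constant $y$ with $\EE|X_z/k-y|\le\varepsilon$, where $\varepsilon=2k^{-1/12}$.
The marking probabilities were chosen so that
$\EE\bigl(X_z\mathbf 1[z\text{ is free}]\bigr)=\eta^2d(z)$. Hence
\[
 y\,\PP(z\text{ is free})\le\eta^2d(z)/k+\varepsilon ,
\]
and \eqref{eq:free} gives $y\le\eta^2+\varepsilon/\eta$. Since
$4\varepsilon\le\eta^6$, Markov's inequality yields
\[
 \PP(X_z>D)\le\frac{\varepsilon}{\eta^3-\varepsilon/\eta}\le\frac{\eta^3}2 .
\]
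This proves \eqref{eq:load}.

Call an edge $zz'$ of $M$ \emph{open} if it is marked, both its ends are free,
and $X_z,X_{z'}\le D$. Each edge is open with probability at least
$\eta^2-\eta^3$. In every outcome, each node meets at most $D$ open edges.

\medskip
\emph{Step 3: all colours at once.}
Run an independent copy of this experiment for each colour $c$ that occurs in a
list, and write $\sigma^c$ for its packing. We seek an outcome in which:
\begin{enumerate}[label=(\roman*)]
\item every light vertex $v$ is open for at least $(1+7\eta)\eta^2k$ colours of
$L(v)$;
\item every $v\in T_F\cap W_{F,\tau}$ has at least $(1+7\eta)m_{F,\tau}$
colours $c\in L(v)$ with $\sigma^c(F)=\tau$.
\end{enumerate}
Each of these counts is a sum of independent indicators. By Step~2, its mean is
at least the required value multiplied by
\[
 \frac{(1+10\eta)(1-2\eta)}{1+7\eta}\ge\frac1{1-\eta/2}.
\]
The required values are at least $\sqrt k$. By Chernoff's inequality, each
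requirement fails with probability at most
$\exp(-\eta^2\sqrt k/8)\le\exp(-k^{2/5})$.

There are at most $k^2$ requirements for the vertices of any strip $F$. They
depend only on the marks and the values $\sigma^c(F')$ in strips $F'$ within
distance two of $F$. By Lemma~\ref{lem:rounding}(e), they depend only on random
choices within distance $k^{1/7}+2$ of $F$. Each failure event is therefore
mutually independent of all but at most
\[
 k^2(2k)^{2k^{1/7}+5}=\exp\bigl(o(k^{2/5})\bigr)
\]
of the others. The Local Lemma gives an outcome satisfying (i) and (ii), which
we fix.

\medskip
\emph{Step 4: colouring the light vertices.}
Give each edge $v$ of $M$ the list of those colours of $L(v)$ for which it is
open. We have $D\ge\sqrt k$, so $D^{-\beta}\le\eta$, and by (i) these lists
have size at least $(1+D^{-\beta})D$. Also $2\sqrt k\le D^{2/3}$.
Theorem~\ref{thm:DP} gives a proper edge colouring of $M$ from these lists.

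Light vertices in a common hub share an end in $M$. So do two light vertices of
the same strip $F$: either both are incident with the node $F$, or one of them
is incident with both hubs of $F$. By (S1), the light vertices are properly
coloured in $G$. Moreover,
\begin{equation}\label{eq:empty}
 \text{if a light vertex of $F$ has colour $c$, then $\sigma^c(F)=\varnothing$,}
\end{equation}
because either the node $F$ or both hubs of $F$ are free in $\sigma^c$.

\medskip
\emph{Step 5: colouring the rest of each strip.}
Fix $F$, and label each colour $c$ with $\sigma^c(F)$, which is heavy in $F$ or
empty. From the lists of the non-light vertices of $F$, delete the at most
$4\sqrt k$ colours used on its light vertices. By \eqref{eq:empty}, the deleted
colours all have label $\varnothing$, and $4\sqrt k\le\eta\,m_{F,\varnothing}$.
Put $n_\tau=(1+6\eta)m_{F,\tau}$. By (ii), every vertex of
$T_F\cap W_{F,\tau}$ still has at least $n_\tau$ colours of label $\tau$. By
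\eqref{eq:m}, every list still has size at least
\[
 (1+10\eta)k-4\sqrt k\ge(1+6\eta)(1+\eta)k\ge\sum_\tau n_\tau .
\]

Since $\eta^2n_\tau\ge k^{2/5}$, Lemma~\ref{lem:separation} applies to the
parts $W_{F,\tau}$ with $B=B_F$. The sublists on $W_{F,\tau}$ have size at
least
\[
 (1-\eta)n_\tau\ge(1+4\eta)m_{F,\tau}\ge m_{F,\tau}+m_{F,\tau}^{1-\gamma},
\]
where we used $m_{F,\tau}^{-\gamma}\le k^{-\gamma/2}\le\eta$. Each
$G[W_{F,\tau}]$ is basic, so Theorem~\ref{thm:basic} colours it from these
sublists. By Lemma~\ref{lem:separation}(b) and the deletion above, the whole
strip $F$ is now properly coloured.

It remains to consider an edge between different strips. By (S1) it lies in a
hub $p$. Step~4 covers the case in which both ends are light, so suppose that
one end is a non-light vertex of $F$ with colour $c$. By
Lemma~\ref{lem:separation}(c) and \eqref{eq:type}, we have $p\in\sigma^c(F)$.
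If the other end were light and had colour $c$, then $p$ would be free in
$\sigma^c$. If it were non-light and had colour $c$, then a second strip would
occupy $p$. Both are impossible.

Thus $G$ is properly coloured from $L$, and
$\ch(G)\le\lceil k+10k^{1-\delta}\rceil$.
\end{proof}

\section{Consequences}

An \emph{atom} of $G$ is a maximal connected induced subgraph with no clique
cutset. Our first consequence contains the main theorem of \cite{MNS} as the
case in which every atom is perfect. It is a short application of the following
results of that paper.
\begin{enumerate}[label=(M\arabic*)]
\item In a claw-free perfect graph with $\omega\le k$, every proper colouring
of a possibly empty clique of simplicial vertices extends to the whole graph
from lists of size $k$ on the other vertices \cite[Theorem~1.2]{MNS}.
\item Let $G$ be a connected claw-free graph with a clique cutset and no
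simplicial vertex. Then either $G$ is of interval type, and hence
$\omega(G)$-choosable, or $V(G)$ has a partition $V_1,C_1,C_2,V_2$ such that
$V_1,V_2\ne\varnothing$, the set $C_1\cup C_2$ is a clique, and there are no
edges between $V_1$ and $C_2\cup V_2$ or between $V_2$ and $C_1$. This combines
\cite[Corollary~6.7 and Lemmas~7.2, 7.3]{MNS}; the dichotomy is due to
Chudnovsky and Seymour.
\end{enumerate}

\begin{corollary}\label{cor:atom}
Let $G$ be a claw-free graph with at most one imperfect atom $H$, and take $H$
to be empty if there is none. Then $\ch(G)=\max\{\omega(G),\ch(H)\}$. In
particular, $G$ is chromatic-choosable if $H$ is a fuzzy circular interval
graph, or if $\chi(H)+C\chi(H)^{1-\delta}\le\omega(G)$.
\end{corollary}

\begin{proof}
Put $k=\max\{\omega(G),\ch(H)\}$; clearly $\ch(G)\ge k$. A minimal imperfect
graph is connected and has no clique cutset, so every minimal imperfect induced
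subgraph of $G$ lies in $H$. Hence an induced subgraph that meets $H$ in a
possibly empty clique is perfect.

We show by induction that every induced subgraph $G'$ containing $H$ is
$k$-choosable. By (M1), we may assume that $H$ is nonempty and $G'$ is
connected. A noncomplete atom has no simplicial vertex. Thus a simplicial
vertex of $G'$ lies outside $H$, and it can be coloured last. If $G'$ has no
clique cutset, then $G'=H$.

By (M2), only the case of a partition $V_1,C_1,C_2,V_2$ remains. Since $H$ is
an atom, we may assume by symmetry that it avoids $V_2$. Colour $G'-V_2$ by
induction, and uncolour $C_2$. The graph $G'-V_1$ is perfect, and $C_1$ is a
clique of simplicial vertices in it. By (M1), the colouring of $C_1$ extends to
$C_2\cup V_2$. This set has no neighbour in $V_1$, so $G'$ is properly
coloured.

The last assertion follows from Theorems~\ref{thm:circular}
and~\ref{thm:main}.
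\end{proof}

Line graphs of multigraphs are claw-free, so Theorem~\ref{thm:main} gives a
quantitative form of Kahn's theorem \cite{Kahn00} for the list chromatic index
$\ch'$.

\begin{corollary}
Every multigraph $M$ satisfies $\ch'(M)\le\chi'(M)+C\chi'(M)^{1-\delta}$.
\end{corollary}

Theorem~\ref{thm:main} also carries bounds on the chromatic number over to
lists. Chudnovsky and Ovetsky \cite{CO} proved $\chi\le3\omega/2$ for
quasi-line graphs, and King and Reed \cite{KR} proved
$\chi\le\lceil(\Delta+1+\omega)/2\rceil$ for claw-free graphs.

\begin{corollary}
Quasi-line graphs satisfy $\ch\le3\omega/2+O(\omega^{1-\delta})$. Claw-free
graphs with at least one edge satisfy
$\ch\le(\Delta+\omega)/2+O(\Delta^{1-\delta})$.
\end{corollary}

\begin{thebibliography}{99}
\small
\bibitem{Alon92} N. Alon, Choice numbers of graphs: a probabilistic approach,
\emph{Combin. Probab. Comput.} 1 (1992), 107--114.
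\bibitem{Alon} N. Alon, Combinatorial Nullstellensatz, \emph{Combin. Probab.
Comput.} 8 (1999), 7--29.
\bibitem{AFK} S. Arora, A. Frieze and H. Kaplan, A new rounding procedure for
the assignment problem with applications to dense graph arrangement problems,
\emph{Math. Program.} 92 (2002), 1--36.
\bibitem{CVZ} C. Chekuri, J. Vondr\'ak and R. Zenklusen, Multi-budgeted
matchings and matroid intersection via dependent rounding, \emph{Proc. SODA}
2011, 1080--1097.
\bibitem{CO} M. Chudnovsky and A. Ovetsky, Coloring quasi-line graphs,
\emph{J. Graph Theory} 54 (2007), 41--50.
\bibitem{CS5} M. Chudnovsky and P. Seymour, Claw-free graphs. V. Global
structure, \emph{J. Combin. Theory Ser. B} 98 (2008), 1373--1410.
\bibitem{CS6} M. Chudnovsky and P. Seymour, Claw-free graphs VI. Colouring,
\emph{J. Combin. Theory Ser. B} 100 (2010), 560--572.
\bibitem{DP} M. Delcourt and L. Postle, Finding an almost perfect matching in a
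hypergraph avoiding forbidden submatchings, arXiv:2204.08981.
\bibitem{Galvin} F. Galvin, The list chromatic index of a bipartite multigraph,
\emph{J. Combin. Theory Ser. B} 63 (1995), 153--158.
\bibitem{GM} S. Gravier and F. Maffray, Graphs whose choice number is equal to
their chromatic number, \emph{J. Graph Theory} 27 (1998), 87--97.
\bibitem{GMP} S. Gravier, F. Maffray and L. Pastor, On the choosability of
claw-free perfect graphs, arXiv:1506.02576.
\bibitem{HML} D. Hermelin, M. Mnich and E. J. van Leeuwen, Parameterized
complexity of induced graph matching on claw-free graphs, \emph{Algorithmica}
70 (2014), 513--560; arXiv:1206.7105.
\bibitem{Kahn96} J. Kahn, Asymptotically good list-colorings, \emph{J. Combin.
Theory Ser. A} 73 (1996), 1--59.
\bibitem{Kahn00} J. Kahn, Asymptotics of the list-chromatic index for
multigraphs, \emph{Random Structures Algorithms} 17 (2000), 117--156.
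\bibitem{KR} A. D. King and B. A. Reed, Claw-free graphs, skeletal graphs, and
a stronger conjecture on $\omega$, $\Delta$, and $\chi$, \emph{J. Graph Theory}
78 (2015), 157--194.
\bibitem{MNS} S. Mishra, N. Narayanan and U. Shankar, Claw-free perfect graphs
are chromatic-choosable, arXiv:2611.01068.
\bibitem{MR} M. Molloy and B. Reed, Near-optimal list colorings, \emph{Random
Structures Algorithms} 17 (2000), 376--402.
\bibitem{NVS} N. Narayanan, N. K. Vasudevan and K. Somasundaram, Elementary
graphs are chromatic-choosable, arXiv:2610.16258.
\bibitem{PW} A. Prowse and D. R. Woodall, Choosability of powers of circuits,
\emph{Graphs Combin.} 19 (2003), 137--144.
\bibitem{Tao} R. Tao, List colouring of circular-arc graphs, arXiv:2611.20947.
\end{thebibliography}

\end{document}
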